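\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Code}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLR}{\textsf{SLR}}
\newcommand{\mypar}[1]{\medskip\noindent\textbf{#1}}

\title{Near-Optimal Hardness of Sparse Linear Regression\\ with Relaxed Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

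\begin{abstract}
In \emph{Sparse Linear Regression} (\SLR) one has $n$ points and a query $q$
in $\R^d$, and looks for $k$ points whose span is closest to $q$. Exhaustive
search takes about $n^k$ time. We show that the exponent remains
$k^{1-o(1)}$ even if the algorithm may use $d-1$ points instead of $k$, and
may return almost the trivial error $\|q\|$.

Our main result is a randomized reduction from 3SAT with $N$ clauses to
$n=2^{O(N/k)}$ points in dimension $d=n^{\Theta(1/k)}$. If the formula is
satisfiable, then $q$ is in the convex hull of $k$ points. If it is not, then
$q$ is almost orthogonal to the span of every $d-1$ points. Under the
randomized Satisfiability Hypothesis this excludes time
$2^{\mathrm{poly}(k)}n^{k^{1-\eps}}$, even when $2^{(\log n)^{1-\eps}}$
points may be used. The same reduction works over every field, and applies to
nearest codeword, minimum distance and shortest vector. Earlier reductions of
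this size gave only a constant gap in the sparsity.
\end{abstract}

\section{Introduction}

An instance of \emph{Sparse Linear Regression} (\SLR) consists of a matrix
$M\in\R^{d\times n}$, a vector $q\in\R^d$ and an integer $k$. A solution is a
vector $x$ with at most $k$ nonzero entries, and its error is $\|q-Mx\|$.
Minimizing the error is NP-hard \cite{Nat95}, and trying all supports takes
$n^k$ least squares computations.

Har-Peled, Indyk and Mahabadi \cite{HIM18} studied how much of this cost
approximation can save. They gave $(1+\eps)$-approximate data structures that
answer a query with roughly $n^{k-1}$ nearest neighbor searches. They also
showed that any approximation of the error needs about $n^{k/2}$ time under
the $k$-sum conjecture.

Their lower bound requires the algorithm to return at most $k$ columns. The
methods used in practice, such as matching pursuit and the Lasso, do not obey
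this rule. They return more columns than the best solution has, and this is
usually acceptable. Here we ask whether such a relaxation can bring the
exponent far below $k$. In the worst case, the answer is no.

\mypar{Geometric interpretation.}
Regard the columns of $M$ as a set $P$ of points. Then \SLR{} asks for the
subspace spanned by $k$ points of $P$ that is nearest to $q$. The affine and
convex variants of \cite{HIM18} ask for the nearest flat and the nearest
simplex. If $q$ is in the span of $P$, Gaussian elimination finds at most $d$
points whose span contains it. The weakest nontrivial request is therefore a
set of $d-1$ points whose span is noticeably closer to $q$ than the origin is.
We prove that this request is hard, even under the promise that $q$ lies in a
simplex with $k$ vertices from $P$.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Sparsity allowed & Time bound & Starting point & See\\
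\hline\hline
$k$ & about $n^{k/2}$ & $k$-sum & \cite{HIM18}\\
$\gamma k$, any constant $\gamma$ & $n^{\Omega(k)}$ & Gap-ETH & \cite{Man20}\\
$\gamma k$, any constant $\gamma$ & $n^{k/\mathrm{polylog}\,k}$ & ETH & \cite{BKM25}\\
$\gamma k$, some constant $\gamma>1$ & $n^{\Omega(k)}$ & ETH & \cite{GLZ26}\\
\hline
$n^{\Omega(1/k)}$ & $n^{\Omega(k)}$ & randomized ETH & Theorem~\ref{thm:matrix}\\
$2^{(\log n)^{1-\eps}}$ & $n^{k^{1-\eps}}$ & randomized SH & Theorem~\ref{thm:lower}\\
\hline
\end{tabular}
\caption{Lower bounds for sparse solutions of linear systems. The first row
is over the reals, the next three are over finite fields, and the last two
hold over both. ETH has recently been reported false (see \cite{MIT26}), so
the rows that mention it should be read as statements about the size of a
reduction.}
\label{tab:results}
\end{table}

\subsection{Our results}

Table~\ref{tab:results} compares our bounds with earlier ones.

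\mypar{The reduction.}
There are absolute constants $k_0$ and $C$ with the following property. Given
a 3-CNF formula with $N$ clauses and an integer $k_0\le k\le N^{1/C}$, we
construct a matrix with $n=2^{\lceil CN/k\rceil}$ columns and entries
$0,\pm1$. If the formula is satisfiable, at most $k$ of the columns sum to
zero. Otherwise, every $n^{1/(2Ck)}$ columns are linearly independent over
every field. This is Theorem~\ref{thm:matrix}, and
Theorem~\ref{thm:points} is its geometric form. Both are unconditional.

\mypar{Conditional lower bound.}
The \emph{Satisfiability Hypothesis} (SH) says that 3SAT needs time
$2^{N^{1-o(1)}}$ \cite{SH90,MIT26}. Assume it for randomized algorithms. Then
no algorithm with running time $2^{\mathrm{poly}(k)}n^{k^{1-\eps}}$ achieves a
nontrivial error for \SLR{} or its two variants, even if it uses $d-1$ points
in dimension $d=\lfloor 2^{(\log n)^{1-\eps}}\rfloor$. See
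Theorem~\ref{thm:lower}.

\mypar{Codes and lattices.}
The same bounds hold for maximum likelihood decoding and minimum distance over
every finite field, and for shortest vector in every $\ell_p$ norm with
$p<\infty$ (Corollary~\ref{cor:other}). Gupta, Lin and Zheng \cite{GLZ26}
asked whether their ETH-based bound $n^{\Omega(k)}$ extends to all constant
factors, and to minimum distance. Theorem~\ref{thm:matrix} provides both
reductions, with randomization. Its constant $C$ does not depend on the
approximation factor.

\mypar{Limitations.}
The constant $C$ is large, so we do not close the gap between $k/2$ and $k-1$
left in \cite{HIM18}. The reduction works for constant $k$, but to contradict
SH we let $k$ grow as an arbitrarily small power of $\log n$. We do not obtain
a sparsity gap of $n^{\Omega(1)}$ with an exponent independent of $k$.

\subsubsection{Detecting affine degeneracy}

Corollary~\ref{cor:other} also gives a gap version of degeneracy testing. In
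dimension $d=\lfloor 2^{(\log n)^{1-\eps}}\rfloor$, the same running time does
not suffice to tell a set in general position from a set in which some $k$
points are already affinely dependent. Here $k$ is much smaller than $d$, so
this says nothing about the conjectured $n^d$ bound in fixed dimension.

\subsection{Related work}

Cardinal and Ooms \cite{CO19} gave further algorithms for the problems of
\cite{HIM18} in fixed dimension. Gupte and Vaikuntanathan \cite{GV21} derived
a bound of $n^{k-o(1)}$ for exact \SLR{} from the minimum-weight clique
hypothesis, which has since been refuted \cite{AV26}.

Foster, Karloff and Thaler \cite{FKT15} ruled out polynomial time, under a
standard assumption, even when the sparsity is relaxed by a factor
$2^{(\log n)^{1-\eps}}$. For the binary nearest codeword problem, NP-hardness
is now known within a factor $n^{1-\eps}$ \cite{Song26}. These results concern
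polynomial time. Our subject is the exponent as a function of $k$.

The closest work is on parameterized coding problems. Every constant factor is
W[1]-hard for nearest codeword and minimum distance \cite{BBE21,BCGR23}. Li,
Lin and Liu \cite{LLL24} obtained exponents $k^{\delta}$, where $\delta$
decreases with the factor. Manurangsi \cite{Man20} obtained a linear exponent
for every constant factor, starting from a satisfiability problem that already
has a gap. From plain 3SAT, the parameterized PCP theorems of Guruswami et al.\
\cite{GLRSW24} and of Bafna, Karthik and Minzer \cite{BKM25} led to the
exponent $k/\mathrm{polylog}\,k$. The exponent in \cite{GLZ26} is linear, for
one fixed factor.

Several of our tools are borrowed. Section~\ref{sec:pcp} uses the test of
tensor codes by planes \cite{BS06,Vid15}, and uses multiplication codes in
place of polynomials, as in \cite{Mei13,BKKMS16}. As in \cite{GLRSW24}, it
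runs many checks in parallel inside a large alphabet. Stopping sets come from
the theory of low-density codes \cite{DPTRU02}. Deducing linear independence
from the absence of small subgraphs of large minimum degree is a step in
\cite{BBE21}. Random sampling followed by deletion is the classical way of
destroying small configurations.

\subsection{Our techniques and sketch of the reduction}

\mypar{A constant gap.}
We first encode the formula by $k$ \emph{parts}. Each part chooses a label of
$O(N/k)$ bits, and each pair of parts performs an equality test. If the
formula is unsatisfiable, a constant fraction of the tests fail. Equality
tests are easy to write as linear equations: make a column for each label, and
let two labels that agree cancel in a common row. This alone gives no large
gap. A linear dependency may use several labels of each part and pair them up
differently for different tests. Two labels of the same part may even cancel
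each other.

\mypar{Pads and random deletion.}
Fix a large constant $\Delta$. Give every set of $\Delta$ parts a string,
called a \emph{pad}, on which they must agree. The pads are arbitrary, so one
solution now has many encodings. Each pad is shared by $\Delta$ columns of the
solution, so the number of free bits is a $1/\Delta$ fraction of the total pad
length of its columns. We delete columns at random, at a rate that barely lets
one encoding survive.

Now consider a dependency when the formula is unsatisfiable. We show that
almost every pad in it is forced to be shared by more than $\Delta$ columns.
Such a dependency has fewer free bits per column than a true solution. A union
bound shows that none of size up to $n^{\Omega(1/k)}$ survives. The number of
parts does not change, and the pads only multiply the label length by a
constant.

\mypar{Cancellation inside a part.}
The main difficulty is that columns of a single part can cancel among
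themselves, and then a pad might be shared by only two columns. We therefore
also delete columns whose pads are nearly identical. After that, a few random
cancellations are unlikely to connect two given columns of a part. Following
cancellations then grows a binary tree whose branches rarely meet, so the pad
is again shared by many columns.

\section{Preliminaries}

\subsection{Notations}

We write $[k]=\{1,\dots,k\}$. Logarithms written $\log$ are to base $2$, and
$\|\cdot\|$ is the Euclidean norm.

\begin{definition}
A \emph{stopping set} of a matrix is a nonempty set $Z$ of columns such that
no row has exactly one nonzero entry in $Z$.
\end{definition}

\begin{observation}\label{obs:stop}
If a matrix with entries $0,\pm1$ has no stopping set of size at most $s$,
then over every field any $s$ or fewer of its columns are linearly
independent.
\end{observation}

Indeed, the support of a nonzero kernel vector is a stopping set.

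\begin{definition}
An \emph{agreement instance} with $k$ parts consists of nonempty finite sets
of labels $A_1,\dots,A_k$ and, for all $i\ne j$, a map $p_{ij}$ defined on
$A_i$ and given as a table. Labels $a\in A_i$ and $b\in A_j$ \emph{agree} if
$p_{ij}(a)=p_{ji}(b)$. The instance is \emph{satisfiable} if some choice of
one label per part agrees on all pairs. It is \emph{$\kappa$-far} if every
such choice disagrees on at least $\kappa k^2$ unordered pairs.
\end{definition}

The next assumption is used only in Section~\ref{sec:final}.

\begin{assumption}[Randomized SH]\label{asm:sh}
There is no $\delta>0$ for which a bounded-error randomized algorithm decides
3-CNF formulas with $N$ clauses in time $2^{O(N^{1-\delta})}$.
\end{assumption}

\subsection{Problems}

Each problem below has parameters $k$ and $s$, and asks to distinguish two
cases.
\begin{enumerate}
\item[I.] \textbf{Relaxed \SLR.} Given $n$ points $P\subset\Z^d$ and a unit
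vector $q$. Either $q$ is in the convex hull of at most $k$ points of $P$, or
$q$ has distance at least $1-2^{-n}$ from the span of every $s$ points of $P$.
\item[II.] \textbf{Maximum likelihood decoding} (equivalently, nearest
codeword). Given a linear system with $n$ unknowns over a fixed finite field.
Either it has a solution of Hamming weight at most $k$, or it has none of
weight at most $s$.
\item[III.] \textbf{Minimum distance.} The same, for nonzero solutions of a
homogeneous system.
\item[IV.] \textbf{Shortest vector} in $\ell_p$, for fixed $1\le p<\infty$.
Given a lattice in $\Z^n$. Either some nonzero lattice vector has
$\|x\|_p^p\le k$, or all of them have $\|x\|_p^p>s$.
\item[V.] \textbf{Affine degeneracy.} Given $n$ points in $\Z^s$. Either some
$k$ or fewer of them are affinely dependent, or every $s+1$ of them are
affinely independent.
\end{enumerate}
A simplex is contained in its affine hull, which is contained in the span of
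its vertices. Hence hardness of Problem I applies to the linear, affine and
convex variants alike. Since the optimum is $0$ in the first case, it applies
to every multiplicative approximation of the error.

\section{From a formula to an agreement instance}\label{sec:pcp}

\subsection{Multiplication codes}

Let $\F$ be the field with $121$ elements. For a linear code
$\Code\subseteq\F^m$, let $\Code^+$ be the span of the coordinatewise products
of four words of $\Code$.

\begin{lemma}\label{lem:code}
For $m=10\cdot 11^e$, $e\ge1$, there is a linear code $\Code\subseteq\F^m$ of
dimension at least $m/10$ that contains the all-ones word, and such that
$\Code^+$ has minimum distance at least $m/5$. It can be found in time
$2^{O(m^2)}$.
\end{lemma}

\begin{proof}
Garcia and Stichtenoth \cite{GS96} construct a function field over $\F$ of
genus at most $11^e=m/10$ with at least $m+1$ rational places. Fix one such
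place. Take the functions that have no other pole, and a pole of order at most
$m/5$ there, and evaluate them at $m$ other rational places. By Riemann--Roch
this code has dimension at least $m/10$, and it contains the constants. A
nonzero combination of products of four such functions has at most $4m/5$
zeros. To find a code with these properties, try all generator matrices.
\end{proof}

Fix such a code. Products of fewer than four words of $\Code$ also lie in
$\Code^+$, and in particular $\Code\subseteq\Code^+$. Choose $H\subseteq[m]$
so that restriction is a bijection from $\Code$ to $\F^H$, and put
$b=|H|\ge m/10$. For $h\in H$, let $e_h\in\Code$ be the word that is $1$ at
$h$ and $0$ elsewhere on $H$. Let $\Code^0$ consist of the words of $\Code^+$
that vanish on $H$.

\subsection{The construction}

\mypar{Input \& task.}
Let $k=3m$ and $N\ge k^4$. The input is a formula with at most $N$ variables,
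in which every clause has one to three literals and every variable occurs at
most three times. We build an agreement instance with $k$ parts.

\mypar{Placing the occurrences.}
Assign to every clause a random element $h_1\in H$, and to every variable a
random element $h_2\in H$, all independently. Each occurrence of a variable in
a clause thereby receives a pair $(h_1,h_2)$. The number of occurrences that
receive a fixed pair has mean at most $3N/b^2$. Its variance is at most
$15N/b^2$, because an occurrence shares its clause or its variable with at
most four others. By Chebyshev's inequality and a union bound, every pair is
received at most $6N/b^2$ times, except with probability
$5b^4/(3N)<0.03$. We assume that this event holds.

Let $D=\lceil 6N/b^3\rceil=O(N/k^3)$. A \emph{slot} is an element of
$H^3\times[D]$. Give each occurrence its own slot, whose first two coordinates
are its pair $(h_1,h_2)$, and regard the slots as unknowns over $\F$.

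\mypar{Equations.}
For a clause, take the product of $1-y$ over the slots $y$ of its positive
literals and of $y$ over the slots of its negative literals. For a variable,
take the differences between the slots of its consecutive occurrences. These
polynomials have a common zero if and only if the formula is satisfiable: from
a common zero, set a variable to true exactly when its slots equal $1$.

For $a\in\{1,2,3\}$ and $i\in[m]$, the \emph{plane} $(a,i)$ is the set of
points of $[m]^3$ whose $a$th coordinate is $i$. If $T$ is an $\F^D$-valued
function defined on this plane, let $T[a,i]\in\F^{H^2\times[D]}$ be its
restriction to the points whose other two coordinates are in $H$.

The polynomials of the clauses assigned to $h$ involve only slots of plane
$(1,h)$. Those of the variables assigned to $h$ involve only slots of plane
$(2,h)$. In both cases there are no more polynomials than slots. After adding
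zero polynomials, they form maps
\[
f_{a,h}:\F^{H^2\times[D]}\to\F^{H^2\times[D]}\qquad(a\in\{1,2\},\ h\in H)
\]
of degree at most three. Extend the notation to all $i\in[m]$ by
$f_{a,i}=\sum_{h\in H}e_h(i)f_{a,h}$.

\begin{observation}\label{obs:mult}
If every coordinate of $T:[m]^3\to\F^D$ lies in
$\Code\otimes\Code\otimes\Code$, then every entry of $f_{a,i}(T[a,i])$, as a
function of $i$, lies in $\Code^+$.
\end{observation}

Indeed, each term is a constant times $e_h$ times at most three words of
$\Code$.

\mypar{Labels.}
The parts are the $3m$ planes. A label of plane $(a,i)$ is a triple
$(T,U_1,U_2)$ of $\F^D$-valued functions on that plane, subject to two
conditions.
\begin{enumerate}
\item[(A)] On every axis-parallel line of the plane, every coordinate of $T$,
$U_1$ and $U_2$ lies in $\Code$, with one exception: on lines in direction
$c\in\{1,2\}$, the coordinates of $U_c$ are required to lie in $\Code^0$
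instead.
\item[(B)] If $a\in\{1,2\}$, then $U_a[a,i]=f_{a,i}(T[a,i])$.
\end{enumerate}
Labels exist: take $T=0$, extend the values prescribed by (B), if any, to
$\Code\otimes\Code$, and set everything else to zero. Labels of two
nonparallel planes agree if they coincide on the common line. Labels of
parallel planes always agree. A part has at most $121^{3Dm^2}=2^{O(N/k)}$
labels.

\subsection{Correctness}

\begin{lemma}\label{lem:pcpyes}
If the formula is satisfiable, so is the agreement instance.
\end{lemma}

\begin{proof}
Extend a common zero of the equations from $H^3$ to a function $T$ on $[m]^3$
with coordinates in $\Code\otimes\Code\otimes\Code$. For $a\in\{1,2\}$ and all
$i$, define $U_a[a,i]$ by (B). Each entry, as a function of $i$, is in
$\Code^+$ by Observation~\ref{obs:mult}, and it vanishes on $H$. So it is in
$\Code^0$. Extend $U_a$ by $\Code$ in the other two directions. The new lines
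in direction $a$ are linear combinations of the old ones, so they are in
$\Code^0$ too. The restrictions of $(T,U_1,U_2)$ to the planes are labels that
agree.
\end{proof}

\begin{lemma}\label{lem:pcpno}
If some choice of labels has fewer than $m^2/100$ disagreeing pairs, then the
formula is satisfiable.
\end{lemma}

\begin{proof}
Call a plane \emph{heavy} if it disagrees with at least $m/10$ planes, and
\emph{light} otherwise. There are fewer than $m/5$ heavy planes.

Two planes that disagree differ in at least $m/5$ points of their common line,
by (A). Through each of these points passes a different plane of the third
direction, which must disagree with one of the two. So one of the two is
heavy. Hence all light planes agree.

Let $G_a$ be the set of $i$ for which $(a,i)$ is light. Since $G_a$ omits
fewer than $m/5$ indices, a word of $\Code^+$ is determined by its values on
$G_a$. The light planes define a single function on $G_1\times G_2\times G_3$.
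In each coordinate, all its lines lie in the restrictions of the codes
prescribed by (A). So that coordinate lies in the tensor product of the three
restricted codes, and it extends to the tensor product of the full codes. Call
the extension $(T,U_1,U_2)$. It coincides with the label of every light plane
on the whole plane, since restriction is injective in both directions of that
plane.

Fix $a\in\{1,2\}$. By Observation~\ref{obs:mult}, each entry of
$U_a[a,i]-f_{a,i}(T[a,i])$, as a function of $i$, lies in $\Code^+$. It
vanishes on $G_a$ by (B), so it vanishes everywhere. For $h\in H$ we have
$U_a[a,h]=0$, and thus $f_{a,h}(T[a,h])=0$. So the restriction of $T$ to $H^3$
is a common zero of the equations.
\end{proof}

\subsection{The result}

Since $m^2/100=k^2/900$, we have proved the following.

\begin{theorem}\label{thm:pcp}
Let $k=30\cdot 11^e$ with $e\ge1$, and let $N\ge k^4$. From a 3-CNF formula
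with at most $N$ variables, each occurring at most three times, a randomized
algorithm constructs in time $2^{O(N/k)}$ an agreement instance with $k$ parts
of size $2^{O(N/k)}$. With probability at least $0.97$, the instance is
satisfiable if the formula is satisfiable, and is $(1/900)$-far if it is not.
\end{theorem}

\section{From an agreement instance to a matrix}\label{sec:amp}

\subsection{The construction}

\mypar{Input \& task.}
Fix $\kappa>0$, and let $\Delta$ be a sufficiently large integer depending
only on $\kappa$. The input is an integer $s\ge1$ and an agreement instance
with $k\ge\Delta^2$ parts, each of size at most $R$. We build a matrix that
has $k$ columns summing to zero if the instance is satisfiable, and no
stopping set of size at most $s$ if it is $\kappa$-far.

\mypar{Parameters.}
Put
\[
w=\binom{k-1}{\Delta-1},\qquad \gamma=\frac1{4\Delta^2},\qquad
\rho=\frac1\Delta-\gamma .
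\]
Let $\ell$ be the least multiple of $4\Delta^2$ for which $L=\ell w$ satisfies
\begin{equation}\label{eq:L}
2^{\gamma L}\ \ge\ 1000\,k\,2^w R\,s^k .
\end{equation}

\mypar{Candidates and ports.}
The letter $\sigma$ always denotes a $\Delta$-element subset of $[k]$. A
\emph{candidate} of part $i$ is a tuple
\[
c=\bigl(i,\ a,\ (z_\sigma)_{\sigma\ni i}\bigr),\qquad a\in A_i,\quad
z_\sigma\in\{0,1\}^\ell .
\]
It has a label $a$ and $w$ \emph{pads} $z_\sigma$, of total length $L$. For
each $j\ne i$ it has the \emph{port}
\[
\bigl(\{i,j\},\ p_{ij}(a),\ (z_\sigma)_{\sigma\supseteq\{i,j\}}\bigr),
\]
which we call its port for $\{i,j\}$. Only candidates of parts $i$ and $j$ can
have this port.

The rows of the matrix are indexed by the ports. The column of $c$ has, in the
row of its port for $\{i,j\}$, the entry $+1$ if $i<j$ and $-1$ if $i>j$. Its
other entries are zero. Thus a nonempty set of candidates is a stopping set
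exactly when each port of each member is shared with another member.

\mypar{Choosing the columns.}
Two distinct candidates of the same part are \emph{close} if they differ in
fewer than $w/(2\Delta)$ pads, whatever their labels. A set of candidates is
\emph{spread} if no two members are close.
\begin{enumerate}
\item[(A)] Sample each candidate independently with probability
$p=2^{-\rho L}$.
\item[(B)] Delete every sampled candidate that is close to another sampled
candidate.
\end{enumerate}
The remaining candidates are the columns. They form a spread set.

\subsection{A solution survives}

\begin{lemma}\label{lem:yes}
If the instance is satisfiable, then with probability at least $0.99$ there
are $k$ columns, one of each part, that sum to zero.
\end{lemma}

\begin{proof}
Fix pairwise agreeing labels $a_1,\dots,a_k$. A choice $z$ of all
$\binom{k}{\Delta}=kw/\Delta$ pads gives a candidate $c_i(z)$ with label $a_i$
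in each part $i$. The candidates $c_i(z)$ and $c_j(z)$ have the same port for
$\{i,j\}$, with opposite signs, so these $k$ columns sum to zero. Let $X$
count the $z$ for which all $k$ candidates are sampled. Its mean is
$\mu=2^{kL/\Delta}p^k$.

Fix $z$ and $I\subseteq[k]$. At least $|I|w/\Delta$ of the sets $\sigma$ meet
$I$. So at most $2^{(k-|I|)L/\Delta}$ choices $z'$ have $c_i(z')=c_i(z)$
exactly for $i\in I$. For such a pair, all the candidates are sampled with
probability $p^{2k-|I|}$. By \eqref{eq:L},
\[
\Ex X^2\le\mu^2\sum_{I\subseteq[k]}\bigl(2^{-L/\Delta}/p\bigr)^{|I|}
=\mu^2\bigl(1+2^{-\gamma L}\bigr)^k\le1.002\,\mu^2 .
\]
Chebyshev's inequality gives $\Pr[X<\mu/2]\le0.008$.

At most $R\,2^w2^{L/(2\Delta)}$ candidates are close to a given one. Also
$\rho-1/(2\Delta)\ge\gamma$. So, given that all $c_i(z)$ are sampled, one of
them is deleted with probability at most $kR\,2^w2^{-\gamma L}\le0.001$. Let
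$Y$ count the $z$ for which all are sampled and at least one is deleted. Then
$\Ex Y\le0.001\mu$, and $\Pr[Y\ge\mu/2]\le0.002$. Hence $X>Y$ with probability
at least $0.99$.
\end{proof}

\subsection{The structure of a stopping set}

In this subsection we fix a spread stopping set $Z$ of candidates, and a
member $c\in Z$ of part $i$. The sampling of columns plays no role here.

\begin{definition}
The graph $G_\sigma$ has as vertices the members of $Z$ whose part is in
$\sigma$. Two of them are adjacent if they share a port for a pair contained
in $\sigma$. For $\sigma\ni i$, let $K(c,\sigma)$ be the component of $c$ in
$G_\sigma$.
\end{definition}

A port for a pair contained in $\sigma$ includes the pad $z_\sigma$. So
$z_\sigma$ is constant on every component of $G_\sigma$. Our goal is to show
that $K(c,\sigma)$ has more than $\Delta$ members for almost all $\sigma$.

\subsubsection{Cancellation inside one part}

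Let $Z_i$ be the set of members of $Z$ of part $i$. A \emph{color} is an
element of $[k]\setminus\{i\}$, and random colors are always uniform and
independent. For $u,v\in Z_i$, write $u\sim_j v$ if they have the same port
for $\{i,j\}$. A tuple of colors \emph{links} $u$ and $v$ if they are joined
by a chain of relations $\sim_j$ in $Z_i$, with every $j$ taken from the
tuple. Put
\[
r=4\lceil\log\Delta\rceil+4,\qquad g=\Bigl\lfloor\frac{\Delta-1}{r}\Bigr\rfloor,
\qquad \beta=\frac{\ln(2\Delta)}{g}.
\]

\begin{lemma}\label{lem:link}
Let $u,v\in Z_i$ be distinct. A tuple of at most $r$ random colors links them
with probability at most $\beta$.
\end{lemma}

\begin{proof}
It suffices to treat tuples of exactly $r$ colors. Let $\theta$ be the
probability in question, and draw $g$ independent tuples. Together they use at
most $\Delta-1$ colors. Complete these, uniformly at random, to a set of
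exactly $\Delta-1$ colors, and add $i$. By symmetry, the resulting set
$\sigma$ is uniform among those containing $i$.

Since $Z$ is spread, $u$ and $v$ have different pads $z_\sigma$ with
probability at least $1/(2\Delta)$. In that event none of the tuples links
them, because $\sim_j$ preserves $z_\sigma$ when $j\in\sigma$. So
$e^{-\theta g}\ge(1-\theta)^g\ge1/(2\Delta)$.
\end{proof}

For every $u\in Z_i$ and every color $j$, fix an element $\pi_j(u)\ne u$ of
$Z_i$ with $\pi_j(u)\sim_j u$. If there is none, put $\pi_j(u)=u$.

\begin{definition}
Let $J=(j_1,\dots,j_r)$ be a tuple of colors. Its \emph{tree} assigns an
element $u_\omega\in Z_i$ to every binary string $\omega$ of length at most
$r$:
\[
u_\emptyset=c,\qquad u_{\omega0}=u_\omega,\qquad
u_{\omega1}=\pi_{j_t}(u_\omega)\quad\text{where } t=|\omega|+1 .
\]
A node $\omega$ with $|\omega|=t-1<r$ \emph{splits} if
$u_{\omega0}\ne u_{\omega1}$. It is \emph{faulty} if it splits and
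$(j_{t+1},\dots,j_r)$ links $u_{\omega0}$ and $u_{\omega1}$. Let $S(J)$ and
$F(J)$ be the sums of $2^{-|\omega|}$ over the splitting nodes and over the
faulty nodes, respectively.
\end{definition}

\begin{lemma}\label{lem:tree}
\textup{(i)} The leaves of the tree of $J$ carry at least $2^{S(J)-F(J)}$
distinct candidates.
\textup{(ii)} For random $J$, we have $\Pr[F(J)\ge1]\le r\beta$.
\end{lemma}

\begin{proof}
(i) Let $n_\omega$ be the number of distinct candidates on the leaves below
$\omega$. Always $n_\omega\ge\sqrt{n_{\omega0}n_{\omega1}}$. Every leaf below
a child of $\omega$ is linked to that child by the later colors. So if
$\omega$ splits and is not faulty, no candidate appears below both children,
and $n_\omega=n_{\omega0}+n_{\omega1}\ge2\sqrt{n_{\omega0}n_{\omega1}}$. Take
logarithms and apply these inequalities from the root down. This gives
$\log n_\emptyset\ge S(J)-F(J)$.

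(ii) The two children of a node of depth $t-1$ are determined by
$j_1,\dots,j_t$, and the later colors are independent of these. By
Lemma~\ref{lem:link} the node is faulty with probability at most $\beta$. Each
of the $r$ levels has total weight $1$, so $\Ex F(J)\le r\beta$. Apply
Markov's inequality.
\end{proof}

\subsubsection{Components are large}

\begin{lemma}\label{lem:large}
Suppose that the instance is $\kappa$-far. If $\sigma$ is uniform among the
sets containing $i$, then $\Pr[\,|K(c,\sigma)|\le\Delta\,]\le\gamma$.
\end{lemma}

\begin{proof}
Draw random colors $j_1,\dots,j_{\Delta-1}$. As $k\ge\Delta^2$, they are
distinct with probability at least $1/2$, and given this,
$\sigma=\{i,j_1,\dots,j_{\Delta-1}\}$ is uniform. It therefore suffices to
bound by $\gamma/2$ the probability that the colors are distinct and
$K=K(c,\sigma)$ has at most $\Delta$ members. We split this event into two
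cases.

\emph{Case 1: $K$ meets every part in $\sigma$.} Then it has exactly one
member in each. Let $j,j'\in\sigma$ be distinct. The member of part $j$ shares
its port for $\{j,j'\}$ with another element of $Z$. That element is in $K$,
so it is the member of part $j'$. Hence any two members of $K$ share a port,
and their labels agree.

Before drawing the colors, define a choice of labels as follows. Let $a_i$ be
the label of $c$. For $j\ne i$, fix an element of $Z$ of part $j$ that shares
a port with $c$, and let $a_j$ be its label. If there is no such element,
choose $a_j\in A_j$ arbitrarily. In Case 1, the fixed elements for
$j\in\sigma\setminus\{i\}$ exist and belong to $K$. So the labels $a_j$,
$j\in\sigma$, agree pairwise.

However, at least $\kappa k^2-k\ge\kappa k^2/2$ unordered pairs of colors have
disagreeing labels. Each of the independent pairs
$(j_1,j_2),(j_3,j_4),\dots$ is such a pair with probability at least $\kappa$.
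So Case 1 has probability at most $(1-\kappa)^{\lfloor(\Delta-1)/2\rfloor}$.

\emph{Case 2: $K$ misses a part in $\sigma$.} Call $j\in\sigma$ \emph{missed}
if $K$ has no member of part $j$. Let $j$ be missed, and let $u\in K$ be of
part $j'$. The port of $u$ for $\{j,j'\}$ is shared with another member of
$K$, which must also be of part $j'$. This has two consequences. First,
$\pi_j(u)\ne u$ for every $u\in K\cap Z_i$ and every missed $j$. Second, $K$
has at least two members in every part that it meets, so at least $\Delta/2$
colors are missed.

Cut $j_1,\dots,j_{gr}$ into $g$ consecutive tuples of length $r$. Fewer than
$r$ colors are left over. Call a tuple \emph{rich} if at least $r/4$ of its
colors are missed. If there are $x$ rich tuples, then
$xr+gr/4\ge\Delta/2-r$. Since $gr\le\Delta$, this gives $x\ge g/4-1\ge g/5$
for large $\Delta$.

Let $J$ be a rich tuple. Its whole tree lies in $K\cap Z_i$. At the level of a
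missed color every node splits, so $S(J)\ge r/4$. By
Lemma~\ref{lem:tree}(i),
\[
F(J)\ge S(J)-\log|K|\ge r/4-\log\Delta\ge1 .
\]
Thus in Case 2 at least $g/5$ tuples have $F(J)\ge1$. The value $F(J)$ depends
only on $J$, so these $g$ events are independent. Each has probability at most
$r\beta=O(\log^3\Delta/\Delta)$, which is at most $2^{-10}$ for large
$\Delta$. So Case 2 has probability at most $2^g(2^{-10})^{g/5}=2^{-g}$.

Finally, $g=\Omega(\Delta/\log\Delta)$. Hence
$(1-\kappa)^{\lfloor(\Delta-1)/2\rfloor}+2^{-g}\le1/(8\Delta^2)=\gamma/2$ once
$\Delta$ is large enough in terms of $\kappa$.
\end{proof}

\subsection{No small stopping set survives}

\begin{lemma}\label{lem:no}
If the instance is $\kappa$-far, then with probability at least $0.99$ the
matrix has no stopping set of size at most $s$.
\end{lemma}

\begin{proof}
Let $Z$ be a spread stopping set of $t\le s$ candidates. By
Lemma~\ref{lem:large}, the total number of components of all the graphs
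$G_\sigma$ is
\begin{equation}\label{eq:comp}
\sum_{c\in Z}\ \sum_{\sigma\ni\,\mathrm{part}(c)}\frac1{|K(c,\sigma)|}
\ \le\ tw\Bigl(\gamma+\frac1{\Delta+1}\Bigr)\ \le\ tw(\rho-\gamma).
\end{equation}
The last step uses $\frac1\Delta-\frac1{\Delta+1}\ge3\gamma$, which holds for
$\Delta\ge3$.

We count such sets by describing them. Order $Z$ arbitrarily. Record the part
and the label of each member, which gives at most $(kR)^t$ possibilities. For
each port of each member, record the position of the first member that has
this port, which gives at most $s^{kt}$ possibilities. These records determine
all the graphs $G_\sigma$. It remains to record one $\ell$-bit pad for each
component. By \eqref{eq:comp}, this gives at most $2^{tL(\rho-\gamma)}$
possibilities.

A given set of $t$ candidates is sampled with probability $2^{-\rho Lt}$. By
\eqref{eq:L}, the probability that some spread stopping set of size at most
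$s$ is sampled is at most
\[
\sum_{t\ge1}\bigl(kR\,s^k2^{-\gamma L}\bigr)^t\le\sum_{t\ge1}1000^{-t}<0.01 .
\]
Every stopping set of the matrix is spread and was sampled.
\end{proof}

\subsection{The result}

There are at most $kR\,2^L$ candidates. The minimality of $\ell$ gives
$2^{\gamma L}\le1000\,k\,4^wR\,s^k$, and $w\le k^{\Delta-1}$. Together with
Lemmas~\ref{lem:yes} and~\ref{lem:no}, this proves the following.

\begin{theorem}[Gap amplification with the same $k$]\label{thm:amp}
For every $\kappa>0$ there is a constant $\Delta$ with the following property.
Given $s\ge1$ and an agreement instance with $k\ge\Delta^2$ parts of size at
most $R$, a randomized algorithm constructs in time
$\bigl(2^{k^{\Delta-1}}R\,s^k\bigr)^{O(\Delta^2)}$ a matrix with entries
$0,\pm1$. Its columns are divided into $k$ parts, and each column has $k-1$
nonzero entries. With probability at least $0.99$:
\begin{enumerate}
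\item[(i)] if the instance is satisfiable, then some $k$ columns, one of each
part, sum to zero;
\item[(ii)] if the instance is $\kappa$-far, then there is no stopping set of
size at most $s$.
\end{enumerate}
\end{theorem}

\section{Conditional lower bound}

\subsection{From a formula to a matrix}

\begin{theorem}\label{thm:matrix}
There are constants $k_0$ and $C$ with the following property. Given a 3-CNF
formula with $N$ clauses and an integer $k_0\le k\le N^{1/C}$, put
$n=2^{\lceil CN/k\rceil}$. A randomized algorithm constructs in time
$n^{O(1)}$ a matrix $B$ with entries $0,\pm1$. It has $n$ columns, each with
at most $k$ nonzero entries, divided into an even number $k'\le k$ of parts.
With probability at least $0.96$:
\begin{enumerate}
\item[(i)] if the formula is satisfiable, then some $k'$ columns, one of each
part, sum to zero;
\item[(ii)] otherwise, every set of at most $n^{1/(2Ck)}$ columns is linearly
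independent over every field.
\end{enumerate}
\end{theorem}

\begin{proof}
Replace the occurrences of each variable by separate copies, tied together by
a cycle of implications. The new formula has at most $3N$ variables, each
occurring at most three times. Let $k'>k/11$ be the largest number of the form
$30\cdot11^e$ that is at most $k$. Let $\Delta$ be the constant of
Theorem~\ref{thm:amp} for $\kappa=1/900$. Take $k_0$ and $C$ so large that
$k'\ge\Delta^2$ and $N\ge\max(k^4,k^\Delta)$.

Apply Theorem~\ref{thm:pcp} with $k'$ parts, and then Theorem~\ref{thm:amp}
with $s=\lceil2^{N/k^2}\rceil$. Each of $2^{k^{\Delta-1}}$, $R$ and $s^{k}$ is
$2^{O(N/k)}$, with an absolute constant. So the running time and the number of
columns are at most $n$ if $C$ is large enough. Add columns to the first part
until there are exactly $n$, each with a single $1$ in a new row. These belong
to no stopping set. Finally $n^{1/(2Ck)}\le2^{N/k^2}\le s$, and (ii) follows
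from Observation~\ref{obs:stop}.
\end{proof}

\subsection{From a matrix to a point set}

\begin{theorem}\label{thm:points}
In the setting of Theorem~\ref{thm:matrix}, let $2\le d\le n^{1/(2Ck)}$. A
randomized algorithm constructs in time $n^{O(1)}$ a list $P$ of $n$ points in
$\Z^d$. For $q=(0,\dots,0,1)$, with probability at least $0.95$:
\begin{enumerate}
\item[(i)] if the formula is satisfiable, then $q$ is the centroid of at most
$k$ points of $P$;
\item[(ii)] otherwise, $q$ has distance at least $1-2^{-n}$ from the span of
every $d-1$ points of $P$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G$ be a matrix with $d-1$ rows whose entries are independent and uniform
in $[100\,d\,n^d]$. The entries of $GB$ have absolute value at most
$E=100\,k\,d\,n^d$. Put $\lambda=2^nd\,(dE)^d$, and let $P$ consist of the
points $(\lambda Gv,1)$, where $v$ runs over the columns of $B$. All these
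numbers have $n^{O(1)}$ bits. Columns that sum to zero give points with
centroid $q$, which proves (i).

For (ii), take any $d-1$ columns of $B$. They are independent, so the
determinant of their images under $G$ is a nonzero polynomial of degree $d-1$
in the entries of $G$. By the Schwartz--Zippel lemma and a union bound, all
these determinants are nonzero with probability at least $0.99$.

Let $V$ be one of these square matrices. Its singular values are at most $dE$,
and their product is a positive integer. So $\|Vx\|\ge(dE)^{-d}\|x\|$ for all
$x$. Consider the combination of the corresponding points with coefficient
vector $x$, and let $y$ be the sum of the coefficients. Since
$|y|\le d\|x\|$, its squared distance from $q$ is
\[
\lambda^2\|Vx\|^2+(1-y)^2\ \ge\ 4^ny^2+(1-y)^2\ \ge\ \frac{4^n}{4^n+1}
\ \ge\ (1-2^{-n})^2 .\qedhere
\]
\end{proof}

\subsection{The result}\label{sec:final}

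\begin{theorem}[Relaxed \SLR]\label{thm:lower}
Suppose that Assumption~\ref{asm:sh} holds, and fix $0<\eps<1$ and $a\ge1$. No
bounded-error randomized algorithm solves Problem I in time
\[
2^{k^a}\cdot n^{k^{1-\eps}}\cdot(\text{input length})^{O(1)},
\]
even when $d=\lfloor2^{(\log n)^{1-\eps}}\rfloor$ and $s=d-1$.
\end{theorem}

\begin{proof}
Fix any $0<\delta\le\min\{1/C,\ \eps/3,\ 1/(2a)\}$. Given a formula with $N$
clauses, where $N$ is large, put $k=\lfloor N^\delta\rfloor$. Then
$\log n\ge N^{1-\delta}\ge N^{2/3}$, so $k=o((\log n)^\eps)$. It follows that
\begin{equation}\label{eq:room}
2^{(\log n)^{1-\eps}}+1\le n^{1/(2Ck)} ,
\end{equation}
and Theorem~\ref{thm:points} applies with the stated $d$. Run the supposed
algorithm on the resulting instance, with its error reduced to $0.1$. This
decides the formula with probability at least $0.85$, in time
\[
2^{\sqrt N}\cdot2^{O(N/k^{\eps})}\cdot2^{O(N/k)}=2^{O(N^{1-\delta\eps})}.
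\]
This contradicts Assumption~\ref{asm:sh}.
\end{proof}

In particular, no algorithm with this running time can return $d-1$ points
whose error is at most $\alpha\cdot\mathrm{OPT}_k+0.99\|q\|$. Here
$\mathrm{OPT}_k$ is the best error achievable with $k$ points in any of the
three variants, and $\alpha$ is any finite factor.

\begin{corollary}\label{cor:other}
Under Assumption~\ref{asm:sh}, the same running time is impossible for
Problems II--V with $s=\lfloor2^{(\log n)^{1-\eps}}\rfloor$.
\end{corollary}

\begin{proof}
Choose $k$ as in the previous proof, and let $B$ be the matrix of
Theorem~\ref{thm:matrix}. If the formula is unsatisfiable, any $s+1$ or fewer
columns of $B$ are independent, by \eqref{eq:room}. It remains to turn $B$
into an instance of each problem.

For minimum distance, use the system $Bx=0$. For decoding, add the equation
that the unknowns of the first part sum to $1$. The solution from
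Theorem~\ref{thm:matrix}(i) satisfies it, and every solution is a nonzero
kernel vector of $B$.

For shortest vector, use the lattice $\{x\in\Z^n:Bx=0\}$, a basis of which can
be computed in polynomial time. Every integer vector has $\|x\|_p^p$ at least
its Hamming weight, with equality for $0/1$ vectors.

For affine degeneracy, negate the columns of half of the $k'$ parts. The
dependency in Theorem~\ref{thm:matrix}(i) then has coefficients that sum to
zero, so it is an affine dependency. Project to $\Z^s$ by a random matrix with
entries in $[100\,s\,n^{s+1}]$. This preserves affine dependencies. If the
formula is unsatisfiable, any $s+1$ columns have $s$ linearly independent
differences. By the Schwartz--Zippel lemma, all these sets of differences
remain independent with probability at least $0.99$.
\end{proof}

\end{document}
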